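\documentclass{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\yin}{y_{\mathrm{in}}}
\DeclareMathOperator*{\esssup}{ess\,sup}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\title{Unbounded amplification of uniformly small perturbations
in one-dimensional gas dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The pointwise stability theory of viscous shock waves \cite{Liu,HRZ} applies to
localized perturbations. We show that, for the Navier--Stokes equations of an
ideal polytropic gas, stability fails for perturbations that are only uniformly
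small. Every shock profile and every constant state has perturbations,
arbitrarily small in $C^k$, that drive pressure, density, temperature and
velocity above any given bound. The growth comes from the Euler equations, for
which we construct continuous data, arbitrarily close to a constant state, whose
solution develops infinite pressure in finite time without first forming a shock.
In particular, the sup-norm estimate of Glimm and Lax does not extend to full gas
dynamics. The key observation is that a weak entropy grating can strengthen a
compression wave while nearly conserving the $L^2$ norm of its slope. We repeat
this effect on a sequence of shrinking scales.
\end{abstract}

\section{Introduction}\label{introduction}

Following the work of Liu \cite{Liu}, Zumbrun--Howard \cite{ZH} and
Mascia--Zumbrun \cite{MaZ}, Howard, Raoofi and Zumbrun \cite{HRZ} obtained a sharp
pointwise description of a perturbed viscous shock of arbitrary amplitude. Apart
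from structural conditions, their theorem has two hypotheses. The profile must
satisfy an Evans function condition. The perturbation must be localized: small in
$H^5$ and bounded, with two derivatives, by a small multiple of $(1+|x|)^{-3/2}$.
The first hypothesis has since been verified or bypassed in important cases; see
\cite{HH} for isentropic flow with density-dependent viscosity and \cite{Hu} for
sufficiently strong ideal-gas shocks. The second has been relaxed, for instance
to periodic perturbations \cite{HY}.

The natural end point of this program is to ask whether a perturbation that is
uniformly small stays uniformly small. For a scalar law the maximum principle
bounds the solution. For genuinely nonlinear inviscid systems of two equations
near a constant state, the answer is yes, by the theorem of Glimm and Lax
\cite{GL,BCM}. For the three equations of gas dynamics the question has, to our
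knowledge, remained open, with or without viscosity and even at a constant state.
In this paper we show that the answer is no, and that there is no bound at all.

Consider the compressible Navier--Stokes equations in Lagrangian coordinates,
\begin{equation}\label{NS}
\begin{aligned}
v_t-u_x&=0,\\
u_t+p_x&=(\mu u_x/v)_x,\\
(e+u^2/2)_t+(pu)_x&=\big((\kappa\theta_x+\mu uu_x)/v\big)_x,
\end{aligned}
\qquad p=\frac{\theta}{v},\quad e=\frac{\theta}{\gamma-1},
\end{equation}
where $\gamma>1$ and $\mu,\kappa$ are any smooth positive functions of
$(v,\theta)$. We write $\bU=(v,u,\theta)$, with $v,\theta>0$. Setting
$\mu=\kappa=0$ gives the \emph{Euler equations}. By a \emph{shock profile} we mean
a smooth traveling wave $\bar\bU(x-ct)$ of \eqref{NS} that tends to states
$\bU_\pm$ at $\pm\infty$, with all derivatives tending to zero; see \cite{Gi}.
Our first result is the following.

\begin{theorem}\label{viscous}
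Let $\bar\bU$ be a constant state or a shock profile of \eqref{NS}. For all
$\delta,\Lambda>0$ and $k\in\mathbb{N}$ there are $T>0$ and a smooth solution
$\bU$ of \eqref{NS} on $\R\times[0,T]$ such that
\begin{equation}\label{small}
\bU(\cdot,0)-\bar\bU\in C_c^\infty(\R),\qquad
\|\bU(\cdot,0)-\bar\bU\|_{C^k}\le\delta,
\end{equation}
while at some point $(x,T)$
\begin{equation}\label{large}
\min\{p,\ 1/v,\ \theta,\ u\}>\Lambda .
\end{equation}
\end{theorem}

Thus no shock profile of an ideal gas is orbitally stable in the uniform norm,
whatever its strength or spectrum. We deduce this from an inviscid statement.

\begin{theorem}\label{classical}
Let $\bar\bU$ be a constant state. For all $\delta,\Lambda>0$ and
$k\in\mathbb{N}$ there are $T>0$ and a $C^\infty$ solution of the Euler equations
on $\R\times[0,T]$ satisfying \eqref{small} and \eqref{large}.
\end{theorem}

Carried out infinitely many times, the same construction gives blow-up.

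\begin{theorem}\label{blowup}
Let $\bar\bU$ be a constant state and $\delta>0$. There is a continuous weak
solution $\bU$ of the Euler equations on $\R\times[0,1)$ such that:
\begin{itemize}
\item[(i)] $\bU(\cdot,0)-\bar\bU$ has compact support and
$\|\bU(\cdot,0)-\bar\bU\|_{L^\infty}\le\delta$;
\item[(ii)] $p$ and $u$ are Lipschitz on $\R\times[0,t]$ for every $t<1$, and the
entropy is independent of $t$ and smooth for $x\ne0$;
\item[(iii)] at $x=0$, each of $p$, $1/v$, $\theta$, $u$ tends to $+\infty$ as
$t\to1$.
\end{itemize}
\end{theorem}

\begin{remark}
By weak--strong uniqueness \cite{D}, the solution in Theorem \ref{classical} is
the only entropy solution with its data that takes values in a compact set of
states. So no choice of entropy solutions can restore a Glimm--Lax estimate. In
the same way, Theorem \ref{viscous} rules out any $L^\infty$ bound for the
vanishing viscosity approximation that depends only on the range of the data.
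\end{remark}

\begin{remark}
There is no conflict with \cite{HRZ}: our perturbations are very wide, and hence
large in the norms used there. The growth takes place in an end state, far from
the shock layer, which is why the Evans function cannot detect it.
\end{remark}

\begin{remark}
The entropy in Theorem \ref{blowup} has infinite total variation. This is to be
expected, since Chen, Young and Zhang \cite{CYZ} bound smooth solutions in terms
of that variation and the range of the data. We do not address blow-up from $BV$
data, or continuation past the blow-up time.
\end{remark}

Amplification and blow-up are known for specially constructed $3\times3$ systems
\cite{JMR,Y,J,BJ}, none of which is the Euler system. For gas dynamics, the
sup-norm estimates and long existence times of Temple--Young \cite{TY1} and
Qu--Xin \cite{QX} depend on the total variation of the data.

Our argument draws on several earlier ideas. Resonant reflection of sound by
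entropy waves was studied by Majda and Rosales \cite{MR}, and the first-order
transmission formula \eqref{transmission} is of the type found by O'Doherty and
Anstey \cite{OA}. We use position as the evolution variable, as Temple and Young
do in their construction of periodic sound waves \cite{TY2}. The picture of layers
shrinking to a point goes back to Zababakhin \cite{Za}, who proposed on physical
grounds that alternating heavy and light layers can amplify a shock without limit.

In our setting the layers have arbitrarily small contrast, and the main obstacle
is that sound steepens. Fine oscillations placed in the initial pressure would
break long before they could be used. We therefore put the fine structure in the
entropy, which does not move, and let a focusing compression wave generate its own
small scales. The wave crosses an entropy grating and emerges slightly stronger.
Its leading part, no larger than the gain, runs ahead and raises the ambient
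pressure. The rest is a compression wave of the original relative strength, which
focuses onto a much smaller grating, and the process repeats.

\medskip
{\bf Plan of the paper.} Section \ref{preliminaries} contains the characteristic
form of the equations and two stability lemmas. In Section \ref{nonlinear} we
prove the three theorems, assuming two propositions. Section \ref{linear} gives
the linear estimate responsible for the gain. The two propositions are proved in
Sections \ref{amplifiers} and \ref{gluing}.

\section{Preliminaries}\label{preliminaries}

\subsection{Characteristic form}

Fix a constant state $(v_*,u_*,\theta_*)$, put $K_*=v_*p_*^{1/\gamma}$, and define
\begin{equation}\label{variables}
m^2=\frac{vp^{1/\gamma}}{K_*},\qquad
h=\frac{2\sqrt{\gamma K_*}}{\gamma-1}\,p^{\frac{\gamma-1}{2\gamma}},\qquad
\beta=\frac{\gamma+1}{\gamma-1}.
\end{equation}
The quantity $m$ is a function of the entropy, so $m=m(x)$ in a flow without
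shocks. We call it the \emph{medium}. The Lagrangian sound speed equals
$c_*h^\beta/m$ for a constant $c_*>0$. In the coordinate $y=c_*^{-1}\int_0^x m$,
the Euler equations become a system for $U=(h,u)$:
\begin{equation}\label{sys}
u_y+m\sigma(h)h_t=0,\qquad mh_y+\sigma(h)u_t=0,\qquad \sigma(h)=h^{-\beta}.
\end{equation}
Conversely, let $m$ be continuous and let $U$ be a Lipschitz solution of
\eqref{sys}. Then $v_t=u_x$, $u_t+p_x=0$ and $e_t=-pv_t$, so \eqref{variables}
defines a continuous weak solution of the Euler equations.

Constants solve \eqref{sys} in every medium. The system is invariant under
translations, under dilations of $(y,t)$, under $u\mapsto u+\mathrm{const}$, and
under
\begin{equation}\label{scaling}
U(y,t)\mapsto AU(y,A^\beta t),\qquad A>0.
\end{equation}

Let $D_\pm=\partial_y\pm\sigma\partial_t$. The integral curves of $D_+$ and $D_-$
are the $+$ (right-moving) and $-$ (left-moving) characteristics. Set
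\[
n=\sqrt m,\qquad r=\frac{n'}{n},\qquad q=-\frac{\sigma'}{2n\sqrt\sigma}>0,\qquad
\Phi(h)=\int_1^h\sigma^{-1/2},
\]
\[
w=u+mh,\quad z=u-mh,\quad
R=\frac{\sqrt\sigma}{n}(u_t+mh_t),\quad S=\frac{\sqrt\sigma}{n}(u_t-mh_t).
\]
From \eqref{sys},
\begin{equation}\label{wz}
D_+w=m'h,\quad D_-z=-m'h,\quad
D_+h=-\frac{\sqrt\sigma}{n}S,\quad D_-h=-\frac{\sqrt\sigma}{n}R,
\end{equation}
\begin{equation}\label{RSy}
R=-(\sigma m)^{-1/2}(w_y-m'h),\qquad S=(\sigma m)^{-1/2}(z_y+m'h).
\end{equation}
The next identities are due to Lax \cite{Lax} for constant $m$; for variable
entropy see \cite{C,CYZ}.

\begin{lemma}
Let $m$ be smooth and let $U$ be a Lipschitz solution of \eqref{sys}. Along almost
every characteristic,
\begin{gather}
D_+R=qR^2-rS,\qquad D_-S=qS^2-rR,\label{ric}\\
D_+(R-n'\Phi)=qR^2-n''\Phi,\qquad D_-(S-n'\Phi)=qS^2-n''\Phi.\label{ric2}
\end{gather}
\end{lemma}

\begin{proof}
Put $A=R/\sqrt\sigma$ and $B=S/\sqrt\sigma$. Differentiating \eqref{sys} in $t$
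gives
\[
A_y+(\sigma A)_t=-rB,\qquad B_y-(\sigma B)_t=-rA
\]
in the sense of distributions. The characteristic flows are bi-Lipschitz, so along
almost every characteristic $D_+A=-\sigma'h_tA-rB$ and $D_-B=\sigma'h_tB-rA$.
Here $h_t=(A-B)/2n$. When we multiply by $\sqrt\sigma$ and use \eqref{wz}, the
terms in $AB$ cancel and \eqref{ric} follows. Finally, \eqref{wz} gives
$rS=-n'D_+\Phi$ and $rR=-n'D_-\Phi$, whence \eqref{ric2}.
\end{proof}

A \emph{simple wave} is a solution with $m=1$ and $z$ constant. In it, $h$ is
constant on the lines $t-\sigma(h)y=\mathrm{const}$, $S=0$, and
$R=2\sqrt\sigma\,h_t$. If $h$ is nondecreasing in $t$, these lines diverge to the
left. The wave then extends to the left indefinitely, and $R\ge0$ decreases as it
does so.

For $h_1<h_2$, the \emph{centered fan of type $(h_1,h_2)$} is the simple wave in
$t\le0$ with $\sigma(h)=t/y$ in the sector $y/h_1^\beta\le t\le y/h_2^\beta$,
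$y<0$, with $h=h_1$ ahead of this sector and $h=h_2$ behind it. It is a
compression wave that focuses at the origin.

\subsection{Stability of Lipschitz solutions}

We use the standard local theory for \eqref{sys} with smooth $m$ \cite{LY}. The
Cauchy problem is locally well posed with either $t$ or $y$ as evolution variable.
So is the mixed problem on a rectangle, solved from right to left, with $w$
prescribed on the top side and $z$ on the bottom side. Solutions are unique in
domains of determinacy. They continue as long as $h$ stays in a compact subset of
$(0,\infty)$ and $R,S$ stay bounded, and smooth Cauchy data give smooth solutions.
The existence interval depends only on these bounds, so the theory extends from
$C^1$ to Lipschitz data by approximation.

For bounded functions on an interval or a rectangle, write $f_\ell\prec f$ if
there are $\eps_\ell\to0$ (as $\ell\to0$) with the following property: at almost
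every point $P$, the value $f_\ell(P)$ lies within $\eps_\ell$ of the interval
between the essential infimum and supremum of $f$ on the
$\eps_\ell$-neighborhood of $P$.

\begin{lemma}\label{stability}
Let $m$ be smooth and let $U$ be a Lipschitz solution of \eqref{sys} on $\Omega$,
with $\inf h>0$. Consider either of the following problems.
\begin{itemize}
\item[(a)] $\Omega=\R\times[t_1,t_2]$, and data $U_\ell$ are given on $t=t_1$.
For large $|y|$ we have $m=1$, and $U_\ell=U$ is constant.
\item[(b)] $\Omega=[y_1,y_2]\times[t_1,t_2]$, and data $U_\ell$ are given on the
side $y=y_2$, equal to $U$ at its end points. The boundary conditions are
$w_\ell=w$ on $t=t_2$ and $z_\ell=z$ on $t=t_1$.
\end{itemize}
Suppose the data are Lipschitz and satisfy
\begin{equation}\label{prec}
U_\ell\to U\ \text{uniformly},\qquad R_\ell\prec R,\qquad S_\ell\prec S.
\end{equation}
Then for small $\ell$ there is a Lipschitz solution $U_\ell$ on all of $\Omega$,
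and \eqref{prec} holds on $\Omega$.
\end{lemma}

\begin{proof}
As long as $U_\ell$ exists, \eqref{wz} gives
\[
D_+^\ell(w_\ell-w)=m'(h_\ell-h)+\big(\sigma(h)-\sigma(h_\ell)\big)w_t,
\]
and similarly for $z$. By Gronwall's inequality, $U_\ell-U$ is bounded by a
constant times its size on the initial side. The constant depends only on $m$ and
$U$. Consequently, characteristics of $U_\ell$ and of $U$ with nearby starting
points stay uniformly close.

By \eqref{ric2}, $\tilde R=R-n'\Phi$ solves along $+$ characteristics the scalar
equation
\[
d\tilde R/dy=q(\tilde R+n'\Phi)^2-n''\Phi,
\]
whose coefficients are continuous functions of $(y,h)$ alone. Take a $+$
characteristic of $U_\ell$. Its starting value of $\tilde R_\ell$ lies, up to
$o(1)$, between the starting values of $\tilde R$ on two nearby characteristics of
$U$. On the initial side this is the hypothesis, and on the top side in case (b)
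it follows from \eqref{RSy}.

The two reference solutions are uniformly bounded, and the coefficients of the
three equations differ by $o(1)$. By comparison and continuous dependence for
scalar equations, $\tilde R_\ell$ stays between the reference solutions up to
$o(1)$. If a reference characteristic leaves $\Omega$ first, the remaining length
is $o(1)$ and does not affect this conclusion. The same argument applies to $S$.
These bounds continue $U_\ell$ to all of $\Omega$ and give \eqref{prec}.
\end{proof}

\subsection{Viscous approximation}

Let $(\mathrm{NS}_\nu)$ denote \eqref{NS} with $\mu,\kappa$ multiplied by
$\nu\in(0,1]$, written as an evolution equation for $\bU=(v,u,\theta)$:
\[
\bU_t+A(\bU)\bU_x=\nu\big(B(\bU)\bU_x\big)_x+\nu\,G(\bU,u_x).
\]
Here $B=v^{-1}\mathrm{diag}(0,\mu,(\gamma-1)\kappa)$ and
$G=(0,0,(\gamma-1)\mu u_x^2/v)$. The matrix $A$ is symmetrized by
$A^0=\mathrm{diag}(p/v,\,1,\,1/((\gamma-1)\theta))$. We recall the following
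standard estimate; see \cite{K} for the method, and for local existence and
persistence of regularity.

\begin{lemma}\label{approx}
Let $\tilde\bU$ be smooth on $\R\times[0,T]$, with values in a compact set of
states and bounded derivatives. Suppose it solves $(\mathrm{NS}_\nu)$ up to a
residual $\mathcal E$. If $\sup_t\|\mathcal E\|_{H^2}$ is small enough, then the
solution $\bU$ with the same initial data exists on $[0,T]$, is smooth, and
satisfies
\[
\sup_t\|\bU-\tilde\bU\|_{H^2}\le C\sup_t\|\mathcal E\|_{H^2}.
\]
The smallness threshold and $C$ depend on $T$ and the bounds for $\tilde\bU$, but
not on $\nu$.
\end{lemma}

\begin{proof}
Put $\bV=\bU-\tilde\bU$, and let $\bV^{II}$ consist of its last two components.
Define
\[
E=\sum_{j\le2}\int\partial_x^j\bV\cdot A^0(\bU)\partial_x^j\bV\,dx,\qquad
D=\|\bV^{II}_x\|_{H^2},
\]
and suppose that $E$ is small. The first-order terms contribute at most $CE$ to
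$E'$, by symmetry and the embedding $H^2\subset W^{1,\infty}$. We also have
$\|A^0(\bU)_t\|_{L^\infty}\le C(1+\nu D)$. The viscous terms occur only in the last
two equations. After one integration by parts in those of divergence form, they
contribute at most $-c\nu D^2+C\nu DE^{1/2}+CE$. Hence
$E'\le CE+C\|\mathcal E\|_{H^2}^2$. Gronwall's inequality and continuation
complete the proof.
\end{proof}

\section{Nonlinear analysis: Proof of Theorems
\ref{viscous}--\ref{blowup}}\label{nonlinear}

Let $U_*=(h_*,u_*)$ be the reference state. All simple waves in this section have
$z=z_*:=u_*-h_*$, so their states are specified by $h$ alone.

\begin{definition}
A pair $(m,U)$, with $U$ a solution of \eqref{sys} in the strip $-1\le t\le0$ or
in the half-plane $t\le0$, \emph{focuses with type $(h_1,h_2)$} if:
\begin{itemize}
\item[(F1)] $m$ is smooth and positive, and $m-1$ has compact support in $y<0$;
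\item[(F2)] $U$ is bounded, $\inf h>0$, and $U$ is Lipschitz outside every
neighborhood of the origin;
\item[(F3)] near the origin, $U$ is the centered fan of type $(h_1,h_2)$;
\item[(F4)] on the line $y=0$, $t<0$, we have $z=z_*$, and $h$ is smooth and
nondecreasing.
\end{itemize}
A \emph{flow} is such a pair in the strip, with $U=U_*$ for large $|y|$ and near
the point $(y,t)=(0,-1)$.
\end{definition}

\begin{definition}
An \emph{amplifier} with input $(h_1,h_2)$ and output $(h_1',h_2')$ is a pair
$(m,V)$ in the half-plane that focuses with type $(h_1',h_2')$ and has the
following properties, for some $K$ with $\operatorname{supp}(m-1)\subset(-K,0)$.
\begin{itemize}
\item[(A1)] In $y\le-K$, $V$ is a simple wave rising from $h_1$ to $h_2$. It
carries each value $h\in[h_1,h_2]$ on a single line $t=t_0(h)+\sigma(h)y$, and is
constant on either side of this family of lines. The function $t_0$ is continuous
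on $[h_1,h_2]$ and locally Lipschitz on $(h_1,h_2]$.
\item[(A2)] In $y\ge-K$, $V$ equals the state $h_1$ outside a bounded set.
\end{itemize}
\end{definition}

Seen from far away, an amplifier looks like the centered fan of type $(h_1,h_2)$.
The first proposition says that its actual focus can lie at a higher level with
the same ratio of end states.

\begin{proposition}[Amplifiers]\label{amp}
For every $\delta>0$ there is $\alpha_*(\delta)\in(1,\frac54)$ with the following
property. For each $\alpha'\in(1,\alpha_*(\delta)]$ there is
$g=g(\delta,\alpha')>1$ such that, for all $\alpha\in[\alpha',\frac54]$ and
$h_1>0$, there is an amplifier with
\[
|\log m|\le\delta,\qquad \text{input }(h_1,\alpha h_1),\qquad
\text{output }(gh_1,\alpha'gh_1).
\]
\end{proposition}

The second says that an amplifier can be inserted at the focus of a flow. Put
\[
N(U;s)=\esssup_{y\in\R,\ t\le s}\max(|R|,|S|),\qquad
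N_0(U;s)=\sup_{y=0,\ t\le s}\max(|R|,|S|).
\]

\begin{proposition}[Gluing]\label{glue}
Let $(m,U)$ be a flow of type $(h_1,h_2)$. Let $(\hat m,V)$ be an amplifier with
input $(h_1,h_2)$, output $(h_1',h_2')$ and $|\log\hat m|\le1$. For every
$\eps\in(0,\frac14)$ there are $\ell>0$ and a flow $(m^\sharp,U^\sharp)$ of type
$(h_1',h_2')$ such that:
\begin{itemize}
\item[(i)] $m^\sharp(y)=m(y)\hat m(y/\ell)$, and $\hat m(\cdot/\ell)-1$ is
supported in $(-\eps,0)$, to the right of the support of $m-1$;
\item[(ii)] outside the box $\{|y|\le\eps,\ t\ge-\eps\}$ we have
$|U^\sharp-U|\le\eps$, and $U^\sharp=U$ if also $y\ge0$;
\item[(iii)] $w^\sharp(y,0)=w(y,0)$ and $z^\sharp(y,-1)=z(y,-1)$ for $y\le-\eps$;
\item[(iv)] $N(U^\sharp;s)\le\eps+\max\{N(U;s+\eps),\,2N_0(U;s)\}$ for
$s\le-2\eps$.
\end{itemize}
\end{proposition}

\medskip
\noindent{\bf Proof of Theorem \ref{blowup}.}
Since \eqref{variables} is a homeomorphism, it suffices to make $|\log m|$ and the
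initial value of $|U-U_*|$ less than a constant times $\delta$. We may assume that
$\delta$ is small.

Choose $\alpha_0\in(1,1+\delta)$. Let $U_0$ be the simple wave that consists of
the centered fan of type $(h_*,\alpha_0h_*)$, followed by a constant region and
then a smooth expansion wave returning to $h_*$. With $m_0=1$ this is a flow. Fix
$Y_0>1$ such that $U_0=U_*$ for $|y|\ge Y_0$.

For $i\ge1$ put
\[
\delta_i=2^{-i}\delta,\qquad
\alpha_i=\min\{\alpha_{i-1},\alpha_*(\delta_i)\},\qquad g_i=g(\delta_i,\alpha_i).
\]
In round $i$ we first glue in an amplifier with $|\log m|\le\delta_i$ that changes
the ratio $h_2/h_1$ from $\alpha_{i-1}$ to $\alpha_i$. We then glue in $k_i$ more,
each with $|\log m|\le\delta_i$ and each preserving the ratio $\alpha_i$, where
$g_i^{k_i}\ge2$. Every round at least doubles $h_1$. This produces flows
$(m_j,U_j)$ of types $(h_1^j,h_2^j)$, with $h_1^j\to\infty$. In passing from $U_j$
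to $U_{j+1}$ we use the tolerance
\[
\eps_j=4^{-j-1}\delta\min\{1,\inf h_j\}.
\]

By (i), $m_j$ converges uniformly to a medium $m$ with $|\log m|\le\delta$. It is
smooth for $y\neq0$. It is continuous at $y=0$, with $m(0)=1$, because
$\delta_i\to0$.

By (ii), $U_j$ converges uniformly outside every neighborhood of the origin to a
continuous function $U$. The $h$ component of $U$ is bounded away from zero, and
$|U-U_0|\le\delta$ at $t=-1$.

Fix $s<0$, and choose $J$ with $\sum_{j\ge J}\eps_j\le|s|/4$. By (ii), the values
on $\{y=0,\ t\le s/2\}$ do not change after step $J$. Iterating (iv) gives
\[
N(U_j;s)\le|s|+\max\{N(U_J;s/2),\,2N_0(U_J;s/2)\},\qquad j\ge J.
\]
By \eqref{sys}, the $U_j$ are therefore uniformly Lipschitz on $t\le s$. So $U$ is
Lipschitz there and solves \eqref{sys} in the medium $m$.

Next we check the support. By (ii), $U=U_*$ for $y\ge Y_0$. In $y\le-Y_0$ we have
$m_j=1$ and $h_j\le2h_*$. There $w_j$ and $z_j$ are constant along
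characteristics, and by (iii) $w_j(\cdot,0)$ and $z_j(\cdot,-1)$ take their
reference values. Hence $U_j=U_*$ for $y\le-Y_0-(2h_*)^\beta$, for every $j$.

Finally, $h_j(0,t)$ is nondecreasing in $t$ and equals $h_1^j$ for $t$ near $0$.
Since later steps modify it only for $t$ closer to $0$, and only upward, we get
$h(0,t)\to\infty$ as $t\to0$. At $y=0$ we have $u=h+z_*$ and $m=1$. By
\eqref{variables}, $p$, $1/v$, $\theta$ and $u$ all tend to $+\infty$. A shift of
time by $1$ completes the proof. \hfill$\square$

\medskip
\noindent{\bf Proof of Theorem \ref{classical}.}
Take $(m_j,U_j)$ as above with $j$ large, and take $t_1<0$ with
$h_j(0,t_1)=h_1^j$. Then $m_j$ is smooth, $U_j$ is Lipschitz on $-1\le t\le t_1$,
and \eqref{large} holds at $(0,t_1)$. Mollify $U_j(\cdot,-1)$ in $y$ at scale
$\ell$. By \eqref{RSy}, the resulting $R_\ell$ and $S_\ell$ differ by $o(1)$ from
the mollifications of $R$ and $S$, so \eqref{prec} holds. Lemma
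\ref{stability}(a) gives a solution up to time $t_1$ that is uniformly close to
$U_j$. It is Lipschitz with smooth data, hence smooth. A dilation of $(x,t)$ now
makes the first $k$ derivatives of the data as small as we like. \hfill$\square$

\medskip
\noindent{\bf Proof of Theorem \ref{viscous}.}
Let $\bU_+$ be the limit of $\bar\bU$ at $+\infty$. Let $\bU^E$ be the solution
given by Theorem \ref{classical} for the state $\bU_+$. It solves
$(\mathrm{NS}_\nu)$ up to a residual of size $O(\nu)$ in $H^2$. By Lemma
\ref{approx}, for small $\nu$ there is an exact solution $\bU^\nu$ with the same
data, uniformly close to $\bU^E$. Then
\[
\bU^1(x,t):=\bU^\nu(\nu x,\nu t)
\]
solves \eqref{NS} on some interval $[0,T]$ and satisfies \eqref{small} and
\eqref{large} relative to $\bU_+$. This settles the constant case.

For a shock profile, fix this $\bU^1$ and put
\[
\tilde\bU(x,t)=\bar\bU(x-ct)+\bU^1(x-X,t)-\bU_+ .
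\]
We have $\bU^1-\bU_+\in C([0,T];H^j)$ for all $j$. As $X\to\infty$, the function
$\bar\bU(x-ct)-\bU_+$ tends to zero uniformly on $x\ge X/2$, with all its
derivatives. Meanwhile $\bU^1(x-X,t)-\bU_+$ tends to zero in $H^j(x\le X/2)$. Both
limits are uniform for $t\in[0,T]$. Hence $\tilde\bU$ stays in a fixed compact set
of states, and its residual in \eqref{NS} tends to zero in $H^2$. Lemma
\ref{approx} with $\nu=1$ gives the required solution for large $X$.
\hfill$\square$

\section{The linear gain estimate}\label{linear}

Before proving the deferred propositions, we isolate the effect on which they
rest. Linearize \eqref{ric} about $h=1$, and introduce $\xi=-y$ and the retarded
time $s=t-y$. With $\rho(\xi):=r(-\xi)$, we obtain
\begin{equation}\label{lin}
R_\xi=\rho S,\qquad S_\xi+2S_s=\rho R .
\end{equation}
We place the grating in $0<\xi<L$. On its right we prescribe the transmitted wave
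and require that no wave comes in from that side:
\[
R(0,s)=f(s),\qquad S(0,s)=0 .
\]
Here $f$ is bounded and vanishes for $s<-1$, and we consider only $s\le7$. Then
\begin{equation}\label{Sformula}
S(\xi,s)=\frac12\int_{-1}^s(\rho R)\Big(\xi-\frac{s-s'}2,\,s'\Big)\,ds' ,
\end{equation}
so $S=0$ at $\xi=L+5$. The incident wave that produces $f$ is
$\cT f:=R(L+5,\cdot)$.

Fix $\chi\in C_c^\infty(0,1)$ with $\chi(1-x)=\chi(x)$ and $\int\chi^2=1$. For
large $L\in\pi\mathbb N$ put
\[
\eta=2L^{-5/4},\qquad \omega=\frac{\eta^2L}{4}=L^{-3/2},\qquad \zeta=L^{-7/8},
\qquad\lambda=2\pi+\zeta,
\]
\[
\rho(\xi)=\eta\,\chi(\xi/L)\sin2\xi .
\]
The function $\rho$ is odd about $L/2$. So $m(y)=\exp(2\int_{-\infty}^yr)$ equals
$1$ outside $(-L,0)$, and
\begin{equation}\label{tau}
|\log m|\le2\tau,\qquad \tau:=\int|r|=O(L^{-1/4}).
\end{equation}
Fix also $\varphi\in C_c^\infty(\R)$, with $0\le\varphi\le1$, that is positive
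exactly on $(-1,-\frac12)$ and nondecreasing on $[-1,-\frac34]$.

\begin{lemma}\label{gain}
Let $L$ be large, and then let $b>0$ be small. For
$f=b\varphi+\mathbf 1_{[0,\lambda]}$, the function $\cT f$ has a positive lower
bound on $[-\frac34,\lambda+b]$, and
\begin{equation}\label{gainest}
\int_{-1}^{\lambda+b}\cT f\,ds\le\lambda-\omega^2 .
\end{equation}
\end{lemma}

Since $R$ measures the slope of the wave, \eqref{gainest} says that the whole
incident wave is weaker than the part $\mathbf 1_{[0,\lambda]}$ of the transmitted
one.

\begin{proof}
First let $f$ be arbitrary with $|f|\le1$. By \eqref{Sformula},
$|S|\le C\eta\sup|R|$, so $|R_\xi|\le C\eta^2\sup|R|$. Integrating over $[0,L]$
gives $R=f+O(\omega)$. Since $\omega\le1/L$, and $\chi(\cdot/L)$ varies by
$O(1/L)$ over bounded distances,
\begin{equation}\label{Sapprox}
S(\xi,s)=\frac\eta2\,\chi(\xi/L)\int_{-1}^s\sin(2\xi-s+s')f(s')\,ds'+O(\eta/L).
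\end{equation}
An integration by parts shows that
\[
\int\chi(\xi/L)^2\sin2\xi\,\sin(2\xi-\vartheta)\,d\xi=\frac L2\cos\vartheta+O(1).
\]
From $\cT f=f+\int\rho S\,d\xi$ we therefore obtain
\begin{equation}\label{transmission}
\cT f(s)=f(s)+\omega\int_{-1}^s\cos(s-s')f(s')\,ds'+O(\omega/L).
\end{equation}
Moreover, $\cT f-f$ is continuous in $s$, by \eqref{Sformula}.

Now let $f_0=\mathbf 1_{[0,\lambda]}$. Then $\cT f_0=0$ for $s<0$, and by
\eqref{transmission},
\begin{equation}\label{box}
\begin{aligned}
\cT f_0(s)&=1+\omega\sin s+O(\omega/L),\qquad 0\le s\le\lambda,\\
\cT f_0(\lambda+)&=\omega\sin\zeta+O(\omega/L)>0,
\end{aligned}
\end{equation}
where we have used $\zeta\gg1/L$.

The term $\omega\sin s$ has almost zero mean, so the gain is of second order. We
find it from the energy identity $(R^2-S^2)_\xi=2(S^2)_s$. Integrating over
$[0,L+5]\times[0,\lambda]$ gives
\[
\int_0^\lambda\big((\cT f_0)^2-1\big)\,ds=2\int_0^{L+5}S(\xi,\lambda)^2\,d\xi .
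\]
The interval $[0,\lambda]$ exceeds a full period by $\zeta$. So \eqref{Sapprox}
gives $S(\xi,\lambda)=O(\eta\zeta)$, and the right side is
$O(\omega\zeta^2)=o(\omega^2)$. Using \eqref{box}, we conclude that
\begin{equation}\label{deficit}
2\int_0^\lambda(\cT f_0-1)\,ds=-\int_0^\lambda(\cT f_0-1)^2\,ds+o(\omega^2)
=-(\pi+o(1))\,\omega^2 .
\end{equation}

Finally, \eqref{transmission} shows that $\cT\varphi\ge c\,\omega>0$ on
$[-\frac34,0]$ for large $L$, since there $\cos(s-s')\ge\cos1$. Fix such an $L$.
As $\cT f=b\,\cT\varphi+\cT f_0$ and $\pi/2>1$, both assertions follow from
\eqref{box} and \eqref{deficit} when $b$ is small.
\end{proof}

\section{Nonlinear estimates I: amplifiers}\label{amplifiers}

\noindent{\bf Proof of Proposition \ref{amp}.}
By \eqref{scaling} and a shift of $u$, we may assume that the state ahead of the
wave is $(h,u)=(1,0)$. Let $m$ be the medium of Section \ref{linear}. We choose
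the parameters in the following order. First $L$ is large, so that $2\tau\le\delta$
and $\tau$ is small in terms of $\gamma$. Next $b$ is small. Last,
$\alpha'=1+a\lambda$ with $a$ small. Constants $C$ depend only on $\gamma$,
whereas $O(a)$ and $o(1)$, taken as $a\to0$, may depend on $L$ and $b$. For the
moment the grating lies in $-L<y<0$; we move the focus to the origin at the end.

\medskip
{\it Step 1: the transmitted wave.} Put $g=1+ab\int\varphi$. Define a continuous
nondecreasing function $H$ by
\[
H(s)=1+ab\int_{-\infty}^s\varphi\quad(s\le0),\qquad
H(s)=\alpha'g\quad(s\ge\lambda),
\]
with $\sigma(H)$ affine on $[0,\lambda]$. In $y\ge0$ consider the simple wave with
$z=-1$ that carries the value $H(s)$ on the line $t=s+\sigma(H(s))y$. We use $s$
to label the $+$ characteristics.

The lines with $0\le s\le\lambda$ all meet at one point $(y_f,t_f)$, where
\[
y_f=\frac{\lambda}{\sigma(g)-\sigma(\alpha'g)}=\frac{1+o(1)}{\beta a},\qquad
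t_f=\sigma(g)y_f .
\]
For $s<0$ we have $0\le H'\le ab$. So if $b$ is small, the lines with these labels
do not cross in $y\le2y_f$, and the simple wave is defined up to time $t_f$.

Since $H$ is constant on $[-\frac12,0]$ and on $[\lambda,\infty)$, near
$(y_f,t_f)$ the wave is a centered fan of type $(g,\alpha'g)$. On $y=y_f$,
$t<t_f$, the function $h$ is smooth and nondecreasing. On $y=0$ we have $S=0$, and
$R/2a\to f$ uniformly, with $f$ as in Lemma \ref{gain}.

\medskip
{\it Step 2: crossing the grating.} Solve \eqref{sys} leftward from $y=0$ to
$\yin:=-L-5$. By \eqref{wz}, \eqref{ric} and Gronwall's inequality, the solution
$V$ exists for small $a$, with $R$, $S$ and $V-(1,0)$ all of size $O(a)$. It equals
$(1,0)$ on the labels $s\le-1$.

The functions $(V-(1,0))/a$ are uniformly Lipschitz. They therefore converge
uniformly to the unique solution of the linearized problem, and the $+$
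characteristics converge to the lines $t=s+y$. Integrate \eqref{ric2} along a $+$
characteristic and divide by $2a$. The quadratic term is $O(a)$, and $\Phi/a$
converges uniformly. Writing $R[y,s]$ for the value of $R$ at position $y$ on the
characteristic labeled $s$, we get
\begin{equation}\label{conv}
R[\yin,s]/2a\to\cT f(s)\quad\text{uniformly for a.e. } s\in[-1,\lambda+b].
\end{equation}

Near the front $s=-1$, where $f$ vanishes, we need a relative estimate. Let
$M_R(s)$ and $M_S(s)$ be the suprema of $|R|$ and $|S|$ over $\yin\le y\le0$ and
all labels $\le s$. Let $M_0(s)=\sup_{s'\le s}R[0,s']$. A $-$ characteristic,
followed to the right, meets only smaller labels. So \eqref{ric} gives
\[
M_S\le\tau M_R+O(a)M_S,\qquad |R[y,s]-R[0,s]|\le\tau M_S+O(a)M_R .
\]
For small $\tau$ and $a$, it follows that
\begin{equation}\label{causal}
M_R(s)\le\tfrac54M_0(s)\le3a,\qquad |R[y,s]-R[0,s]|\le4\tau^2M_0(s).
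\end{equation}
For $-1<s\le-\frac34$, the monotonicity of $\varphi$ gives $M_0(s)\le2R[0,s]$.
Hence $R[\yin,s]\ge\frac12R[0,s]>0$ for these labels. Together with \eqref{conv}
and Lemma \ref{gain}, this shows that $R[\yin,\cdot]$ has a positive lower bound
on every compact subset of $(-1,\lambda+b]$.

Consider a point of $y=\yin$ with label $s\le\lambda+b$. The $-$ characteristic
through it reaches $y=-L$ at the label $s-10+o(1)<-1$, so $z=-1$ at that point.
On these labels, then, $h(\yin,\cdot)$ increases strictly. By \eqref{conv} and
\eqref{gainest}, it rises from $1$ to
\[
1+a\int_{-1}^{\lambda+b}\cT f+o(a)<1+a\lambda=\alpha'\le\alpha .
\]

\medskip
{\it Step 3: the incident wave.} Continue this signal on $y=\yin$ to later times
with the constant slope $h_t=\tau a/2$, until $h$ reaches $\alpha$. After that,
keep it constant. Let $W$ be the simple wave in $y\le\yin$ with this signal. It
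exists for all $t$, since the signal is nondecreasing. By Step 2 it has the form
required in (A1), with input $(1,\alpha)$.

Let $\mathcal D$ be the region on and ahead of the $+$ characteristic labeled
$\lambda+b$, with $t<t_f$. Using $W$ in $y\le\yin$, Step 2 in $\yin\le y\le0$ and
Step 1 in $y\ge0$, we have now defined a solution throughout $\mathcal D$.

\medskip
{\it Step 4: the solution behind $\mathcal D$.} At time $t_-=\yin-2$ the whole
wave $W$ lies to the left of $\yin$. Extend $W(\cdot,t_-)$ to the right by
$(1,0)$, and let $V$ be the solution of the resulting forward Cauchy problem. Both
backward characteristics from a point of $\mathcal D$ stay in $\mathcal D$. So, as
long as it exists, $V$ agrees in $\mathcal D$ with the solution already defined.

At time $t_-$ we have $S=0$ everywhere, and $0\le R\le\tau a$ outside
$\mathcal D$. Suppose that, up to some time less than $t_f$,
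\begin{equation}\label{boot}
|S|\le8\tau a\ \text{ everywhere},\qquad
|R|\le8\tau a\ \text{ outside }\mathcal D,\qquad \tfrac12\le h\le2 .
\end{equation}
Then $|R|\le3a$ throughout the grating, by \eqref{causal}. Every characteristic
crosses the grating at most once, and has length at most $C(t_f-t_-)\le C/a$.
Integrating \eqref{ric}, we find
\begin{align*}
|S|&\le3\tau a+\frac Ca(8\tau a)^2\le4\tau a &&\text{everywhere},\\
|R|&\le\tau a+8\tau^2a+\frac Ca(8\tau a)^2\le2\tau a &&\text{outside }\mathcal D,
\end{align*}
provided $\tau$ is small. By \eqref{wz}, $h$ changes by at most $C\tau$ along a
$+$ characteristic, and initially $1\le h\le\frac54$. Thus all the bounds in
\eqref{boot} improve. Hence $V$ exists up to time $t_f$ and is uniformly Lipschitz
outside $\mathcal D$.

\medskip
{\it Step 5: conclusion.} The region $\mathcal D$ contains all points near
$(y_f,t_f)$ with $t<t_f$, and also the half-line $y=y_f$, $t<t_f$. For
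$t\le t_-$, take $V=W$ extended by $(1,0)$, and translate $(y_f,t_f)$ to the
origin. Steps 1 and 4 give (F1)--(F4), with type $(g,\alpha'g)$. By finite speed
of propagation, $V=W$ far to the left, and elsewhere $V=(1,0)$ outside a bounded
set. This gives (A1) and (A2). Finally, $g$ does not depend on $\alpha$, and
$|\log m|\le\delta$ by \eqref{tau}. \hfill$\square$

\section{Nonlinear estimates II: gluing}\label{gluing}

\noindent{\bf Proof of Proposition \ref{glue}.}
We put a small copy of the amplifier at the focus, keep the flow on its right, and
solve leftward to find the data that produce the result. Let $V_\ell(y,t)=
V(y/\ell,t/\ell)$ and $m^\sharp=m\,\hat m(\cdot/\ell)$.

Choose $d_1\in(0,\eps)$, and then $d\ll d_1$, so that:
\begin{itemize}
\item $m=1$ for $y\ge-d$;
\item $U$ is the centered fan in the box $B=\{|y|\le d,\ -d_1\le t\le0\}$;
\item $U=U_*$ for $|y|\le d$ and $t\le-1+d_1$;
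\item characteristics cross the layer $-d\le y\le0$ in time less than $d_1/8$.
\end{itemize}
Let $G(t)=U(0,t)$ for $-1\le t<0$, extended by constants. Then $G$ is smooth, and
$G'$ is supported in $[-1+d_1,-d_1]$. Decreasing $d$, we may assume that
\eqref{sys}, with $m=1$ and data $G$ at $y=0$, has a smooth solution $G_0$ on
$[-d,0]\times\R$. By uniqueness, $G_0=U$ for $-1\le t\le-d_1/2$.

\medskip
{\it Step 1: the region $y\ge0$.} Define $U^\sharp=V_\ell$ in $B$, and
$U^\sharp=U$ in the rest of the region $y\ge0$. For small $\ell$, property (A2)
shows that the two definitions agree near the part of $\partial B$ where they
meet. Both are equal there to the state $h_1$.

\medskip
{\it Step 2: the layer $-d\le y\le0$.} Let $G_\ell$ solve \eqref{sys} leftward in
the medium $m^\sharp$, with data $G$ at $y=0$. In $-K\ell\le y\le0$, the variable
$Y=y/\ell$ turns the system into
\[
\partial_YG_\ell+\ell\,\mathcal A(Y,G_\ell)\,\partial_tG_\ell=0,\qquad -K\le Y\le0 .
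\]
The matrix $\mathcal A$ and its symmetrizer $\mathrm{diag}(\hat m^2,1)$ are smooth
and independent of $\ell$. The usual energy estimate therefore gives existence for
small $\ell$, together with
\begin{equation}\label{thin}
\|G_\ell(y,\cdot)-G\|_{H^3(\R)}\le C\ell,\qquad -K\ell\le y\le0 .
\end{equation}
To the left of $-K\ell$, the functions $G_\ell$ and $G_0$ solve the same system.
By continuous dependence, $G_\ell$ exists up to $y=-d$, and $G_\ell-G_0\to0$ in
$C^1([-d,-K\ell]\times\R)$.

For $-\frac34d_1\le t\le-\frac12d_1$ in the layer, $G_\ell$ equals the state $h_1$
by finite speed of propagation. So does $V_\ell$, by (A1) and (A2). We may thus
define
\[
U^\sharp=G_\ell\quad(t\le-d_1/2),\qquad U^\sharp=V_\ell\quad(t\ge-\tfrac34d_1).
\]

\medskip
{\it Step 3: the trace on $y=-d$.} We claim that $U^\sharp(-d,\cdot)$ satisfies
\eqref{prec} as $\ell\to0$. For $t\le-d_1/2$ this follows from Step 2. For later
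times both $U^\sharp$ and $U$ are simple waves, so $S^\sharp=S=0$. They take the
value $h\in[h_1,h_2]$ at the times
\[
\ell t_0(h)-d\sigma(h)\qquad\text{and}\qquad -d\sigma(h),
\]
respectively. This gives uniform convergence. The corresponding slopes $h_t$ are
\[
\frac1{\ell t_0'(h)+d|\sigma'(h)|}\qquad\text{and}\qquad\frac1{d|\sigma'(h)|} .
\]
The lines in (A1) do not cross in $y\le-K$, so $t_0'\ge-K|\sigma'|$. Hence the
first slope lies between $0$ and $1+o(1)$ times the second. Also, $t_0'$ is
bounded on compact subsets of $(h_1,h_2]$, so the first slope converges to the
second uniformly on such sets.

At the two edges of the fan, $R$ takes both the value $0$ and the fan value in
every neighborhood. Therefore $R^\sharp\prec R$, which proves the claim. Note also
that $U^\sharp(-d,t)=U(-d,t)$ for $t$ near $-1$ and near $0$.

\medskip
{\it Step 4: the region $y\le-d$.} Here $m^\sharp=m$. Apply Lemma
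\ref{stability}(b) on $[-Y,-d]\times[-1,0]$, with $Y$ large and fixed. For small
$\ell$ this extends $U^\sharp$ to that rectangle as a Lipschitz solution
satisfying \eqref{prec} and (iii). Far to the left we have $m=1$, the boundary
values of $w$ and $z$ are the reference ones, and $w$ and $z$ are constant along
characteristics. So $U^\sharp=U_*$ near $y=-Y$, and we extend it by $U_*$.

\medskip
The pair $(m^\sharp,U^\sharp)$ inherits (F3) from $V$, and (F4) from $U$ and $V$.
It is therefore a flow of type $(h_1',h_2')$, and (i)--(iii) hold for small
$\ell$.

It remains to check (iv). For $y\ge0$ and $t\le-2\eps$, nothing has changed. For
$y\le-K\ell$, the bound follows from Steps 2 and 4. In $-K\ell\le y\le0$, put
$\hat n=\hat m(y/\ell)^{1/2}\in[\frac12,2]$. By \eqref{thin},
\[
R^\sharp(y,t)=\tfrac12(\hat n^{-1}+\hat n)R(0,t)
+\tfrac12(\hat n^{-1}-\hat n)S(0,t)+O(\ell),
\]
and the same formula holds with $R$ and $S$ interchanged. Hence
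$\max(|R^\sharp|,|S^\sharp|)\le2N_0(U;s)+O(\ell)$ there for $t\le s$. This proves
(iv). \hfill$\square$

\end{document}
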